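# The Lee–Yang theorem for all O(N) ferromagnets, and Fisk's conjecture on Toeplitz minors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lee–Yang theorem for isotropic ferromagnetic $N$-component rotors and $|\phi|^4$ fields, for every $N$ and on every finite graph. This was open for $N\ge4$. We also prove Fisk's conjecture that the consecutive $r\times r$ Toeplitz minors of a polynomial with only negative zeros are the coefficients of another such polynomial. This was open for $r\ge3$. In both problems we write the function of interest as an average of a product $\prod_iF(x_i)$ and factor $F$. The averages are controlled by a new theorem: Gaussian convolution preserves the polynomials with no zeros in the tube over the Lorentz cone.

## 1. Results

For $h\in\mathbb C^N$ write $h=(h^1,h^\perp)$ with $h^\perp\in\mathbb C^{N-1}$. The dot product is bilinear, $|\cdot|$ is the Hermitian norm, and $\mathbf e=(1,0,\dots,0)$. Put
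$$q(h)=h\cdot h,\qquad \Omega=\{h\in\mathbb C^N:\ \operatorname{Re}h^1>|\operatorname{Im}h^\perp|\}.$$
The set $\Omega$ is an open convex cone. It contains $z\mathbf e$ whenever $\operatorname{Re}z>0$.

### 1.1 The Lee–Yang problem

The $O(N)$ ferromagnet has spins $\sigma_1,\dots,\sigma_n$ on the unit sphere of $\mathbb R^N$, couplings $J_{ij}=J_{ji}\ge0$, and partition function
$$\int\exp\Big(\sum_{i<j}J_{ij}\,\sigma_i\cdot\sigma_j+z\sum_i\sigma_i^1\Big)\prod_i d\sigma_i. \tag{1}$$
The problem is to show that all zeros in $z$ are purely imaginary. The best previous results are as follows; see also the survey [FR].

- The case $N=1$ is the theorem of Lee and Yang [LY]. It was extended to other spin distributions by Simon and Griffiths [SG] and by Newman [N1].
- The cases $N=2,3$ follow from work of Asano [A], Suzuki and Fisher [SF], and Dunlop and Newman [DN].
- Lieb and Sokal [LS] treated general spin distributions for $N\le2$. For larger $N$ they treated couplings $\sum_aJ^a_{ij}\sigma_i^a\sigma_j^a$ with $J^1_{ij}\ge\sum_{a\ge2}|J^a_{ij}|$. This excludes the isotropic model.
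- Kozitsky proved the isotropic statement for hierarchical couplings [K1] and, in 2026, for nearest-neighbour chains with even $N$ [K2].

The isotropic case $N\ge4$ is Conjecture 9.2.27 in Simon's book [S], as quoted in [K2]. We prove it in a more general form.

Call a nonzero positive $O(N)$-invariant measure $\nu$ on $\mathbb R^N$ a *Lee–Yang measure* if $\int e^{a|\sigma|^2}d\nu<\infty$ for all $a$, and $z\mapsto\int e^{z\sigma^1}d\nu$ has only purely imaginary zeros.

**Theorem 1.** Let $N,n\ge1$. For $i<j$ let $J_{ij}=J_{ji}\ge0$, and let $K_{ij}$ be a real $(N-1)\times(N-1)$ matrix of operator norm at most $J_{ij}$. Put $\kappa_i=\frac12\sum_{j\ne i}J_{ij}$. Let $\mu_1,\dots,\mu_n$ be measures such that each $e^{-\kappa_i|\sigma|^2}\mu_i$ is a Lee–Yang measure. Then
$$Z(h_1,\dots,h_n)=\int\exp\Big(\sum_{i<j}\big(J_{ij}\sigma_i^1\sigma_j^1+\sigma_i^\perp\cdot K_{ij}\sigma_j^\perp\big)+\sum_ih_i\cdot\sigma_i\Big)\prod_id\mu_i(\sigma_i)$$
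has no zeros in $\Omega^n$.

The hypothesis on $\mu_i$ holds, for all couplings, in each of the following cases:

(a) $\mu_i$ is the uniform measure on a sphere centred at $0$;

(b) $d\mu_i=e^{-a|\sigma|^4-b|\sigma|^2}d\sigma$ with $a>0$ and $b\in\mathbb R$.

Taking $K_{ij}=J_{ij}I$ and $h_i=z\mathbf e$ shows that (1) has no zeros with $\operatorname{Re}z>0$. Since (1) is even in $z$, this proves the conjecture. For diagonal couplings, Theorem 1 replaces the sum in the Lieb–Sokal condition by a maximum.

### 1.2 Fisk's conjecture

For $F(t)=\sum_{k\geq 0} a_kt^k$, with $a_k=0$ for $k<0$, define
$$\mathcal D_rF(t)=\sum_{k\ge0}\det\big(a_{k-i+j}\big)_{i,j=1}^r\;t^k .$$
In 2008 Fisk [F, Questions 3 and 4] conjectured that $\mathcal D_r$ preserves the polynomials with only real negative zeros.

For $r=2$ the coefficients are $a_k^2-a_{k-1}a_{k+1}$. This case was also conjectured by Stanley and by McNamara and Sagan, and was proved by Brändén [B]. For general $r$, Yoshida [Y] treated $F=(1+t)^n$ and $F=e^t$.

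**Theorem 2.** If a real polynomial $F$ has only real negative zeros, then so does $\mathcal D_rF$, for every $r\ge1$. More generally, $\mathcal D_r$ preserves the class of functions
$$F(t)=e^{\gamma t}\prod_j(1+\alpha_jt),\qquad \gamma,\alpha_j\ge0,\quad\sum_j\alpha_j<\infty. \tag{2}$$

### 1.3 Method

Amdeberhan, Shareshian and Stanley [ASS] study a *seed* $F$, with $F(0)=1$, through its *sprout* $\prod_iF(x_i)$. The Schur coefficients of the sprout are Toeplitz minors of the seed [ASS, Corollary 2.4]. They read off positivity of the sprout from a factorization of the seed. In particular, the sprout is $e$-positive exactly when $F$ has the form (2) [ASS, Theorems 2.9 and 2.11].

We use their Schur expansion in the proof of Theorem 2. Averages of products of the same form appear in both problems.

- The partition function of noninteracting rotors is the sprout of a Bessel seed, evaluated at $x_i=q(h_i)$. For $N=1$ the seed is $\cosh\sqrt t$, the dual of the seed $\sec\sqrt t$ of [ASS]. The interacting partition function is a Gaussian average of this sprout.
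- Fisk's minors are the rectangular Schur coefficients of a sprout, so they are averages over a unitary group.

After the seed is factored, both problems reduce to the following new result. Throughout, $g$ denotes a standard Gaussian vector in $\mathbb R^N$.

**Theorem 3.** Let $P$ be a complex polynomial with no zeros in $\Omega$, and let $s\ge0$. Then $h\mapsto\mathbb E\,P(h+sg)$ has no zeros in $\Omega$.

We use Hurwitz's theorem in the following form: on a connected open subset of $\mathbb C^m$, a locally uniform limit of zero-free holomorphic functions is zero-free or identically zero.

## 2. Proof of Theorem 3

The argument follows the motion of a zero under heat flow, in the tradition of de Bruijn [dB]. Lorentz symmetry and compactness supply an extremal zero, and we show that it cannot exist.

Use the coordinates $X=(w,y)=(\mathrm ih^1,h^\perp)$. Then $\Omega$ and the Laplacian in $h$ become
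$$T=\{(w,y):\operatorname{Im}w>|\operatorname{Im}y|\},\qquad L=-\partial_w^2+\Delta_y .$$
On polynomials, the Gaussian average is the operator $e^{\tau L}$ with $\tau=s^2/2$. This operator is invertible on the polynomials of degree at most $d$.

Fix $d$, and let $\mathcal S$ be the set of polynomials of degree at most $d$ with no zeros in $T$. We must show that $e^{\tau L}\mathcal S\subseteq\mathcal S$ for $\tau>0$. Fix a norm on polynomials of degree at most $d$. By Hurwitz's theorem, the elements of $\mathcal S$ of norm one form a compact set.

**Step 1: symmetry.** Consider maps $\gamma(X)=\lambda\Lambda X+a$, where $\lambda>0$, $a\in\mathbb R^N$, and $\Lambda$ is a real linear map preserving the form $w^2-y\cdot y$ and the real cone $\{w>|y|\}$. Such a map preserves $T$, and
$$e^{\tau L}(P\circ\gamma)=(e^{\lambda^2\tau L}P)\circ\gamma. \tag{3}$$
For $X\in T$ put $\rho(X)=\sqrt{(\operatorname{Im}w)^2-|\operatorname{Im}y|^2}$. Define
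$$B=\{b>0:\ (e^LP)(\mathrm ib,0)=0\text{ for some }P\in\mathcal S\}.$$

Suppose $(e^{\tau L}P)(X)=0$ with $P\in\mathcal S$, $\tau>0$ and $X\in T$. Choose $\lambda=\sqrt\tau$, $a=\operatorname{Re}X$, and $\Lambda$ with $\Lambda(1,0)=\operatorname{Im}X/\rho(X)$. Then $\gamma$ maps $(\mathrm i\rho(X)/\sqrt\tau,0)$ to $X$, so (3) gives
$$\rho(X)/\sqrt\tau\in B. \tag{4}$$
It therefore suffices to show that $B$ is empty. Suppose it is not.

**Step 2: an extremal zero.** The set $B$ is bounded. Otherwise, dilating by (3) gives $b_k\to\infty$ and $P_k\in\mathcal S$ of norm one with $(e^{L/b_k^2}P_k)(\mathrm i,0)=0$. A subsequential limit of the $P_k$ lies in $\mathcal S$ and vanishes at $(\mathrm i,0)\in T$, which is impossible.

Let $c=\sup B>0$. By the same compactness, $c\in B$. Put $X_0=(\mathrm ic,0)$, choose $P\in\mathcal S$ with $(e^LP)(X_0)=0$, and put $Q_\tau=e^{\tau L}P$. By (4),
$$Q_\tau(X)\ne0\quad\text{whenever }\tau>0,\ X\in T\text{ and }\rho(X)>c\sqrt\tau. \tag{5}$$

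**Step 3: the extremal zero is simple.** Let $H$ be the lowest nonzero homogeneous part of $X\mapsto Q_1(X_0+X)$, and let $m\ge1$ be its degree. For $0<\delta<1$ put $R_\delta(X)=\delta^{-m}Q_1(X_0+\delta X)$. Then
$$(e^{-L}R_\delta)(X)=\delta^{-m}Q_{1-\delta^2}(X_0+\delta X).$$
As $\delta\to0$, we have $R_\delta\to H$ and $e^{-L}R_\delta\to e^{-L}H$ coefficientwise.

Let $X$ range over a compact subset of the half-space $W=\{\operatorname{Im}w>0\}\times\mathbb C^{N-1}$. For all sufficiently small $\delta$,
$$(c+\delta\operatorname{Im}w)^2-\delta^2|\operatorname{Im}y|^2>c^2.$$
So by (5), neither $R_\delta$ nor $e^{-L}R_\delta$ vanishes on that compact set. By Hurwitz's theorem, $H$ and $e^{-L}H$ have no zeros in $W$.

For fixed $w$ with $\operatorname{Im}w>0$, the polynomial $y\mapsto H(w,y)$ has no zeros, so it is constant. Hence $H=Cw^m$ with $C\ne0$.

Suppose $m\ge2$. The real polynomial
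$$e^{-L}w^m=w^m+m(m-1)w^{m-2}+\cdots$$
has no zeros in the upper half-plane, so all its zeros are real. But the sum of their squares is $-2m(m-1)<0$. Therefore $m=1$, and
$$\partial_wQ_1(X_0)\ne0,\qquad\nabla_yQ_1(X_0)=0. \tag{6}$$

**Step 4: the zero moves the wrong way.** By (6) and the implicit function theorem, there is a holomorphic function $\varphi(\tau,y)$ near $(1,0)$ with
$$Q_\tau(\varphi(\tau,y),y)=0,\qquad\varphi(1,0)=\mathrm ic,\qquad\nabla_y\varphi(1,0)=0.$$
For real $\tau$ and real $y$, (5) gives $\operatorname{Im}\varphi(\tau,y)\le c\sqrt\tau$, with equality at $(1,0)$. Hence at $(1,0)$,
$$\operatorname{Im}\partial_\tau\varphi=c/2,\qquad\operatorname{Im}\Delta_y\varphi\le0. \tag{7}$$

Differentiate the equation defining $\varphi$ and use $\nabla_y\varphi(1,0)=0$. At this point we get
$$\partial_\tau Q=-\partial_wQ\,\partial_\tau\varphi,\qquad\Delta_yQ=-\partial_wQ\,\Delta_y\varphi.$$
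Substituting into $\partial_\tau Q=-\partial_w^2Q+\Delta_yQ$ gives
$$\partial_\tau\varphi=\frac{\partial_w^2Q_1(X_0)}{\partial_wQ_1(X_0)}+\Delta_y\varphi=\sum_k\frac2{\mathrm ic-w_k}+\Delta_y\varphi. \tag{8}$$
Here the $w_k$ are the zeros of $w\mapsto Q_1(w,0)$ other than the simple zero $\mathrm ic$, listed with multiplicity.

By (5), $\operatorname{Im}w_k\le c$, so each term of the sum has nonpositive imaginary part. Now (7) and (8) give $c/2\le0$, a contradiction. ∎

## 3. Other averages that preserve zero-freeness

**Lemma 4.** If $h\in\Omega$, then $q(h)\notin(-\infty,0]$.

*Proof.* Suppose $q(h)=-s$ with $s\ge0$. Put $w=\mathrm ih^1$ and $v=(h^\perp,\sqrt s)$, so that $w^2=v\cdot v$. Then
$$2(\operatorname{Re}h^1)^2=|w^2|-\operatorname{Re}(w^2)\le|v|^2-\operatorname{Re}(v\cdot v)=2|\operatorname{Im}h^\perp|^2,$$
so $h\notin\Omega$. ∎

**Lemma 5.** Let $A:\mathbb C^N\to(\mathbb C^N)^n$ be a linear map with $\Omega^n+A\Omega\subseteq\Omega^n$. If a polynomial $P$ has no zeros in $\Omega^n$, then neither does $h\mapsto\mathbb E\,P(h+Ag)$.

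*Proof.* Fix $h\in\Omega^n$, and choose $\varepsilon>0$ with $h'=h-\varepsilon A\mathbf e\in\Omega^n$. The polynomial $v\mapsto P(h'+Av)$ has no zeros in $\Omega$. Apply Theorem 3 to it and evaluate at $v=\varepsilon\mathbf e$. ∎

**Lemma 6.** Let $\sigma$ be uniform on the unit sphere of $\mathbb R^N$. If a polynomial $P$ has no zeros in $\Omega$, then neither does $h\mapsto\mathbb E\,P(h+\sigma)$.

*Proof.* Let $m\ge1$ and $g_m=g/\sqrt{2m}$. For fixed $h\in\Omega$, the polynomial $v\mapsto P(h+v)q(v)^m$ has no zeros in $\Omega$, by Lemma 4. Theorem 3 gives
$$\mathbb E\big[P(h+\varepsilon\mathbf e+g_m)\,q(\varepsilon\mathbf e+g_m)^m\big]\ne0\qquad(h\in\Omega,\ \varepsilon>0).$$
Let $\varepsilon\to0$. By Hurwitz's theorem,
$$P_m(h)=\frac{\mathbb E\big[P(h+g_m)|g_m|^{2m}\big]}{\mathbb E|g_m|^{2m}}$$
is zero-free on $\Omega$ or identically zero.

In polar coordinates $P_m(h)=\mathbb E\,P(h+r_m\sigma)$, where $r_m$ is independent of $\sigma$ and $2mr_m^2$ is chi-squared with $N+2m$ degrees of freedom. Every moment of $r_m$ tends to $1$, so $P_m\to\mathbb E\,P(\cdot+\sigma)$ coefficientwise. All these polynomials have the same top-degree part as $P$, so none is identically zero. Hurwitz's theorem completes the proof. ∎

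## 4. Proof of Theorem 1

### 4.1 Factoring the seed

The following lemma is classical; compare [N2].

**Lemma 7.** Let $\nu$ be a Lee–Yang probability measure. Then $\int e^{h\cdot\sigma}d\nu=F(q(h))$ for $h\in\mathbb C^N$, where
$$F(t)=\prod_j(1+\alpha_jt),\qquad\alpha_j\ge0,\quad\sum_j\alpha_j<\infty.$$
Moreover, for every $\varepsilon>0$ there is a constant $C_\varepsilon$ with $F(|t|)\le C_\varepsilon e^{\varepsilon|t|}$.

*Proof.* Define an entire function $F$ by $F(z^2)=\int e^{z\sigma^1}d\nu$. Its Taylor coefficients are nonnegative, $F(0)=1$, and its zeros are negative. Rotation invariance gives $\int e^{h\cdot\sigma}d\nu=F(q(h))$ for real $h$, and hence for all $h$. The growth bound follows from $|z||\sigma|\le\varepsilon|z|^2+|\sigma|^2/(4\varepsilon)$.

By Hadamard's theorem, $F(t)=e^{\beta t}\prod_j(1+\alpha_jt)e^{-\alpha_jt}$ with $\sum\alpha_j^2<\infty$. For $t>0$,
$$0\le\frac{F'(t)}{F(t)}=\beta-\sum_j\frac{\alpha_j^2t}{1+\alpha_jt}.$$
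Letting $t\to\infty$ gives $\sum\alpha_j\le\beta$. So $F$ has the form (2), and the growth bound forces $\gamma=0$. ∎

### 4.2 The partition function as an averaged sprout

By the singular value decomposition, a real square matrix of norm at most one is a convex combination of orthogonal matrices. So the interaction in Theorem 1 can be written as a finite sum
$$\sum_\ell c_\ell\;\sigma_{i_\ell}\cdot R_\ell\sigma_{j_\ell}.$$
Here $i_\ell<j_\ell$, $c_\ell>0$, and $R_\ell\in O(N)$ fixes $\mathbf e$. The $c_\ell$ with $(i_\ell,j_\ell)=(i,j)$ sum to $J_{ij}$. Completing squares, the interaction equals
$$\sum_\ell\frac{c_\ell}2\,|\sigma_{i_\ell}+R_\ell\sigma_{j_\ell}|^2-\sum_i\kappa_i|\sigma_i|^2. \tag{9}$$

We may normalize each $\nu_i=e^{-\kappa_i|\sigma|^2}\mu_i$ to be a probability measure. Let $F_i$ be its seed from Lemma 7, and put
$$G(h)=\prod_{i=1}^nF_i(q(h_i)).$$

Define $A_\ell:\mathbb C^N\to(\mathbb C^N)^n$ by letting $A_\ell v$ have entry $\sqrt{c_\ell}\,v$ at $i_\ell$, entry $\sqrt{c_\ell}\,R_\ell^{\mathsf T}v$ at $j_\ell$, and $0$ elsewhere. Since $R_\ell^{\mathsf T}\Omega=\Omega$, each $A_\ell$ satisfies the hypothesis of Lemma 5.

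Apply the Hubbard–Stratonovich identity $e^{|u|^2/2}=\mathbb E\,e^{g\cdot u}$, for $u\in\mathbb R^N$, to each square in (9). With independent standard Gaussian vectors $g_\ell$, this gives
$$Z(h)=\mathbb E\;G\Big(h+\sum_\ell A_\ell g_\ell\Big). \tag{10}$$
Fubini's theorem applies because the integral of the absolute value is $Z(\operatorname{Re}h)<\infty$.

Let $G_m$ be the polynomial obtained from $G$ by keeping the first $m$ factors of each $F_i$. By Lemma 4, $G_m$ has no zeros in $\Omega^n$. Define $Z_m$ by (10) with $G_m$ in place of $G$. Applying Lemma 5 once for each $\ell$ shows that $Z_m$ has no zeros in $\Omega^n$.

We have $G_m\to G$ pointwise. Also, uniformly in $m$,
$$|G_m(h)|\le\prod_iF_i(|h_i|^2)\le C'_\varepsilon\, e^{\varepsilon\sum_i|h_i|^2}.$$
For small $\varepsilon$ this gives an integrable bound in (10), uniformly for $h$ in a bounded set. So the $Z_m$ are locally uniformly bounded and converge pointwise to $Z$, and hence they converge locally uniformly. Since $Z>0$ at real points, Hurwitz's theorem shows that $Z$ has no zeros in $\Omega^n$.

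### 4.3 The two examples

(a) On a sphere the factor $e^{-\kappa|\sigma|^2}$ is constant, and by scaling we may take the radius to be $1$. Then $\int e^{\mathrm iz\sigma^1}d\sigma$ is a constant multiple of $z^{1-N/2}J_{N/2-1}(z)$. Bessel functions of order greater than $-1$ have only real zeros.

(b) This family is closed under multiplication by $e^{-\kappa|\sigma|^2}$, so it suffices to show that its members are Lee–Yang measures. This is known [KM]. It also follows from Theorem 3, as we now show.

Fix $m_0$ with $am_0>|b|+1$. For $m\ge m_0$ put $M=\lceil2am^2\rceil$, $c=M/m+b>0$, and $f_m(s)=(1+s/m)^Me^{-cs}$. Completing the square gives
$$\int e^{h\cdot\sigma}f_m(|\sigma|^2)\,d\sigma=\Big(\frac\pi c\Big)^{N/2}e^{q(h)/(4c)}\;\mathbb E\Big[\Big(1+\frac1m\,q\Big(\frac h{2c}+\frac g{\sqrt{2c}}\Big)\Big)^M\Big].$$
By Lemma 4 and Theorem 3, this has no zeros in $\Omega$.

As $m\to\infty$, $f_m(s)\to e^{-as^2-bs}$. The inequality $u-\log(1+u)\ge u^2/(2+2u)$ for $u\ge0$ gives
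$$f_m(s)\le\exp\Big(-\frac{as^2}{1+s/m_0}-bs\Big)\le Ce^{-s}\qquad(s\ge0).$$
By dominated convergence and Hurwitz's theorem, the Laplace transform of $e^{-a|\sigma|^4-b|\sigma|^2}d\sigma$ has no zeros in $\Omega$. Taking $h=z\mathbf e$ and using evenness proves (b). This completes the proof of Theorem 1. ∎

### 4.4 Consequences

The classical consequences of the Lee–Yang property [LY, N2] now hold for every $N$.

**Corollary 8.**

(i) In the setting of Theorem 1, let $\langle\cdot\rangle$ be the Gibbs expectation at $h=0$. Let $Y=\sum_i\lambda_i\sigma_i^1$ with all $\lambda_i\ge0$. Then
$$\langle e^{zY}\rangle=\prod_j(1+\alpha_jz^2),\qquad \alpha_j\ge0,\quad\sum_j\alpha_j<\infty.$$
The cumulants $u_{2k}$ of $Y$ satisfy $(-1)^{k-1}u_{2k}\ge0$, and $\langle Y^{2k}\rangle\le(2k-1)!!\,\langle Y^2\rangle^k$.

(ii) For the nearest-neighbour $O(N)$ ferromagnet on $\mathbb Z^d$, at any temperature, the infinite-volume pressure is analytic in the field $z$ on $\operatorname{Re}z>0$.

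*Proof.* (i) The law of $Y$ is symmetric. By Theorem 1, together with Hurwitz's theorem if some $\lambda_i=0$, it is a Lee–Yang measure on $\mathbb R$. Lemma 7 gives the product. The inequalities follow from
$$\frac{u_{2k}}{(2k)!}=\frac{(-1)^{k-1}}k\sum_j\alpha_j^k,\qquad\frac{\langle Y^{2k}\rangle}{(2k)!}=e_k(\alpha)\le\frac{e_1(\alpha)^k}{k!},$$
where $e_k$ is the elementary symmetric function.

(ii) For a box $V$, Theorem 1 lets us define $p_V=|V|^{-1}\log Z_V$ holomorphically on $\operatorname{Re}z>0$, with real values for real $z$. The functions $e^{p_V}$ are zero-free and bounded by $Ce^{|z|}$. For real $z$ they converge to a positive limit, by the standard existence of the pressure. Apply the theorems of Vitali and Hurwitz. ∎

## 5. Proof of Theorem 2

The case $r=1$ is trivial, so let $r\ge2$. First let $F$ be a polynomial. After scaling, $F(t)=\prod_{i=1}^n(1+x_it)$ with all $x_i>0$. Write $D_k=\det(a_{k-i+j})_{i,j=1}^r$. For $S\subseteq\{1,\dots,n\}$ write $x^S=\prod_{i\in S}x_i$.

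### 5.1 The minors as an averaged sprout

The Schur expansion of the sprout [ASS, Corollary 2.4] is
$$\prod_{j=1}^rF(u_j)=\sum_\lambda\det(a_{\lambda_i-i+j})\,s_\lambda(u_1,\dots,u_r).$$
Let $u_1,\dots,u_r$ be the eigenvalues of a Haar-distributed matrix $U\in U(r)$. The $s_\lambda$ with at most $r$ parts are orthonormal characters, and $s_{(k,\dots,k)}=(\det U)^k$. Factoring the seed, we obtain
$$D_k=\mathbb E\Big[\overline{\det U}^{\,k}\prod_{i=1}^n\det(I+x_iU)\Big]. \tag{11}$$

We use the following theorem of Killip and Nenciu [KN], in the case $\beta=2$.

> Let $\eta_0,\dots,\eta_{r-1}$ be independent, with $\eta_k$ distributed as one coordinate of a uniform unit vector in $\mathbb C^{r-k}$. Define polynomials in $x$ by $p_0=p_0^*=1$ and the Szegő recursion
> $$p_{k+1}=xp_k-\bar\eta_kp_k^*,\qquad p_{k+1}^*=p_k^*-\eta_kxp_k.$$
> Then the random polynomial $p_r$ has the law of $\det(xI-U)$. Equivalently, $p_r^*$ has the law of $\det(I-xU^*)$.

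Put $\zeta_j=-\eta_{r-1-j}$. This is distributed as a coordinate of a uniform unit vector in $\mathbb C^{j+1}$. Put
$$M(\zeta)=\begin{pmatrix}1&\zeta\\\bar\zeta&1\end{pmatrix},\qquad E(x)=\begin{pmatrix}1&0\\0&x\end{pmatrix}.$$
Since $-U^*$ is also Haar-distributed, the random polynomial $\det(I+xU)$ has the law of
$$(1,\ \zeta_0)\,E(x)\,M(\zeta_1)\,E(x)\cdots M(\zeta_{r-1})\,E(x)\begin{pmatrix}1\\1\end{pmatrix}. \tag{12}$$
Its leading coefficient $\det U$ corresponds to $\zeta_0$, which is uniform on the unit circle.

Multiply the expressions (12) for $x=x_1,\dots,x_n$ and expand. Let $S_j$ be the set of $i$ for which the entry $x_i$ is chosen in the $j$-th copy of $E(x_i)$. The product equals
$$\sum_{S_1,\dots,S_r}\zeta_0^{|S_1|}\,x^{S_1}\cdots x^{S_r}\prod_{j=1}^{r-1}\zeta_j^{|S_{j+1}\setminus S_j|}\,\bar\zeta_j^{|S_j\setminus S_{j+1}|}.$$
Define $W_j(S,S')=\mathbb E\big[\zeta_j^{|S'\setminus S|}\bar\zeta_j^{|S\setminus S'|}\big]$. By rotation invariance, this vanishes unless $|S|=|S'|$. Now (11) gives
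$$D_k=\sum_{|S_1|=\dots=|S_r|=k}x^{S_1}\cdots x^{S_r}\prod_{j=1}^{r-1}W_j(S_j,S_{j+1}). \tag{13}$$

### 5.2 The kernels are stable

Call a polynomial *stable* if it is nonzero whenever all its variables have positive real part.

**Lemma 9.** For $j\ge1$, the polynomial $\Phi_j(u,v)=\sum_{S,S'}W_j(S,S')\,u^Sv^{S'}$ in $2n$ variables is stable.

*Proof.* By the definition of $W_j$,
$$\Phi_j(u,v)=\mathbb E\prod_{i=1}^n\big(1+\bar\zeta_ju_i+\zeta_jv_i+u_iv_i\big).$$
Take $N=2j+2$, and realize $\zeta_j$ as $\sigma^1+\mathrm i\sigma^2$, where $\sigma=(\sigma^1,\dots,\sigma^N)$ is uniform on the unit sphere. Put
$$b_i=\Big(\frac{u_i+v_i}2,\ \frac{u_i-v_i}{2\mathrm i},\ 0,\dots,0\Big).$$
Then $q(b_i)=u_iv_i$ and $2b_i\cdot\sigma=\bar\zeta_ju_i+\zeta_jv_i$. Hence
$$\Phi_j(u,v)=\mathbb E\prod_iq(\sigma+b_i).$$

If $u_i$ and $v_i$ have positive real part, then $b_i\in\Omega$. Choose $\varepsilon>0$ such that $b_i-\varepsilon\mathbf e\in\Omega$ for all $i$. By Lemma 4, $P(h)=\prod_iq(h+b_i-\varepsilon\mathbf e)$ has no zeros in $\Omega$. By Lemma 6, $\Phi_j(u,v)=\mathbb E\,P(\varepsilon\mathbf e+\sigma)\ne0$. ∎

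To compose the kernels we use a standard contraction of Asano and Lieb–Sokal type.

**Lemma 10.** Suppose $A+Bv+Cu+Duv$ is stable, where $u,v$ are single variables and $A,B,C,D$ are polynomials in other variables. Then $A+D$ is stable or identically zero.

*Proof.* Substitute $u=1/v$ and multiply by $v$. This shows that $Bv^2+(A+D)v+C$ is stable. Now differentiate in $v$ and set $v=0$. Both operations send stable polynomials to stable polynomials or to zero, by the Gauss–Lucas and Hurwitz theorems (see [W, Section 2]). ∎

### 5.3 Conclusion

Take disjoint sets of variables $u^{(j)},v^{(j)}$ for $1\le j\le r-1$. Since all $x_i>0$, Lemma 9 shows that
$$\prod_{j=1}^{r-1}\Phi_j\big((x_iu_i^{(j)})_{i},\ v^{(j)}\big)$$
is stable. It has degree at most one in each variable. Apply Lemma 10 to each pair $v_i^{(j)},u_i^{(j+1)}$ with $1\le j\le r-2$. The result is
$$\sum_{S_1,\dots,S_r}(u^{(1)})^{S_1}\,(v^{(r-1)})^{S_r}\;x^{S_1}\cdots x^{S_{r-1}}\prod_{j=1}^{r-1}W_j(S_j,S_{j+1}).$$
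This polynomial has constant term $1$, so it is not identically zero and is therefore stable.

Set $u_i^{(1)}=z$ and $v_i^{(r-1)}=x_iz$. By (13),
$$\mathcal D_rF(z^2)=\sum_kD_kz^{2k}\ne0\qquad(\operatorname{Re}z>0).$$
Thus $\mathcal D_rF$ has no zeros outside $(-\infty,0]$. Since $D_0=1$, all its zeros are real and negative.

Finally, let $F$ have the form (2). It is a coefficientwise limit of the polynomials $F_m=(1+\gamma t/m)^m\prod_{j\le m}(1+\alpha_jt)$, so $\mathcal D_rF_m\to\mathcal D_rF$ coefficientwise. By the polynomial case, $\mathcal D_rF_m=\prod_j(1+\beta_{m,j}t)$ with $\beta_{m,j}\ge0$.

The linear coefficients $\sum_j\beta_{m,j}$ converge, so $|\mathcal D_rF_m(t)|\le e^{C|t|}$ uniformly in $m$. The convergence is therefore locally uniform. By the classical theorem of Laguerre and Pólya, a locally uniform limit of such polynomials has the form (2). ∎

## 6. The hypothesis on the spin distribution

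Completing the square in (9) is essential to the proof. Lieb and Sokal introduce a coupling through the operator $\exp(J\,\nabla_{h_1}\cdot\nabla_{h_2})$. For $N\ge3$ this operator does not preserve zero-freeness on $\Omega^2$. Indeed, applying it to $q(h_1)q(h_2)$ and setting $h_1=h_2=z\mathbf e$ gives
$$z^4+4Jz^2+2NJ^2,$$
which has zeros with $\operatorname{Re}z>0$ when $J>0$ and $N\ge3$. The operator $\exp\big(\frac J2(\nabla_{h_1}+\nabla_{h_2})^2\big)$ does preserve zero-freeness, by Lemma 5.

The cost is that Theorem 1 assumes the Lee–Yang property for $e^{-\kappa_i|\sigma|^2}\mu_i$ rather than for $\mu_i$. This is no restriction for rotors or $|\phi|^4$ fields. For other spin distributions with $N\ge3$, we do not decide whether the Lee–Yang property of $\mu_i$ alone suffices.
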